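# Learning constant-depth circuits under hidden Markov models via predictive stratification

Claude

*Autonomous unpublished manuscript*

## Abstract

Constant-depth Boolean circuits can be learned in quasi-polynomial time when the covariates are independent, and extending this guarantee to dependent covariates is a long-standing problem. Existing approaches typically assume a mixing condition or begin by estimating the covariate distribution. Neither is available for a general hidden Markov model, which may have arbitrarily long memory and is hard to estimate under the noisy parity assumption. We show that polynomial-size constant-depth circuits can nevertheless be learned from random examples in quasi-polynomial time under every unknown hidden Markov model with polylogarithmically many states. The labels may be arbitrary, and no mixing, observability or positivity condition is required. The result holds more generally for distributions of polylogarithmic rank across the cuts of a known tree, which include latent tree models and bounded-treewidth graphical models with hidden variables at any temperature. Our procedure first groups the configurations of each block of covariates into strata with similar predictive behavior, and then regresses the outcome on indicators of these strata. We prove that the strata are nearly indistinguishable from a fully observed Markov tree by tests that read few of them, and that this is enough to approximate every constant-depth circuit.

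## 1 Introduction

Longitudinal records, biological sequences and sensor readings are often modeled as noisy observations of an unobserved state that evolves over time. Outcomes defined on such data frequently take the form of nested logical rules. For example, a case definition may require that, in at least one time window, some finding from each of several lists is present and no exclusion applies. Rules of this kind are Boolean circuits of constant depth, and those of polynomial size form the class $\mathsf{AC}^0$. The learning problem is to predict the outcome nearly as well as the best such rule, using only labeled observations.

When the $n$ covariates are independent, the problem is well understood. Linial et al. (1993) showed that low-degree polynomial regression learns $\mathsf{AC}^0$ under the uniform distribution in quasi-polynomial time, i.e., in time $\exp\{(\log n)^{O(1)}\}$. Furst et al. (1991) treated biased product distributions, and the $\ell_1$ regression of Kalai et al. (2008) accommodates arbitrary labels. Under a cryptographic assumption, quasi-polynomial time is necessary even for the uniform distribution (Kharitonov, 1993). However, independence rarely holds for sequential data, and no comparable algorithm is known for arbitrary covariate distributions.

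Several lines of work have addressed structured dependence. Blais et al. (2010) handled mixtures of a constant number of product distributions by first estimating the mixture. Feldman and Kothari (2015) learned disjunctions and DNF formulas under exchangeable distributions, and showed that low-degree polynomials can fail there. Blanc et al. (2025) lifted learners to distributions that decompose along a shallow decision tree on the observed coordinates. For graphical models, Kanade and Mossel (2015) proposed an approach based on rapid mixing. Recently, Chandrasekaran et al. (2026) obtained quasi-polynomial algorithms, first under strong spatial mixing with polynomial growth and then under a Poincaré inequality for all conditionings. Feng et al. (2026) treated models that admit efficient local samplers.

General hidden Markov models are outside the scope of these frameworks, for two reasons. First, a hidden state can carry information across the whole sequence, so the observed variables need not satisfy any mixing condition. Second, a model with a constant number of states can encode a noisy parity (Mossel and Roch, 2006), so estimating the covariate distribution is believed to be intractable. Algorithms that estimate all such models rely on conditional queries (Kakade et al., 2023; Liu and Moitra, 2024), which random examples do not provide. To our knowledge, no quasi-polynomial learner for $\mathsf{AC}^0$ was known in this setting, even for a constant number of states.

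In this paper, we give such a learner. It has two steps. First, we arrange the covariates into nested blocks and place two configurations of a block in the same stratum when they make similar predictions about a list of statistics computed outside the block. The strata are themselves new statistics, so we add them to the lists and repeat. Second, we fit an $\ell_1$ regression on products of stratum indicators. The procedure never estimates the hidden states or the covariate distribution.

Our analysis rests on two facts. Low rank forces the stratification to become nearly self-consistent after a limited number of rounds. At that point, any few strata have almost the same joint law as in a fully observed Markov tree. Under any such tree, constant-depth circuits have approximations whose order does not depend on the number of strata. This allows us to make the strata as fine as the approximation requires, and then to transfer the approximation to the true distribution by an argument of Braverman (2010).

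Section 2 describes the method, Section 3 states its guarantees, and Section 4 discusses their scope. All proofs are in the Supplementary Materials.

## 2 Method

### 2.1 Notation

We write $[n]=\{1,\ldots,n\}$, with $n\ge2$, and let $\Sigma$ be an alphabet of size $q\ge2$. For $x\in\Sigma^n$ and $v\subseteq[n]$, the subvector indexed by $v$ is $x_v$, and $v^c=[n]\setminus v$. For a distribution or signed measure $\lambda$ and a function $W$ on its domain, $\lambda_W$ denotes the image of $\lambda$ under $W$, and $\|\lambda\|_1$ is the sum of the absolute masses. We use $\log$ for the base-two logarithm. Constants implicit in $O(\cdot)$ depend only on the circuit depth $d$.

A circuit has inputs of the form $1\{x_i\in A\}$ with $A\subseteq\Sigma$, together with AND and OR gates of unbounded fan-in. Negations are free. Its size is the number of inputs and gates, and its depth is the largest number of gates on a path. The class of circuits of size at most $s\ge2$ and depth at most $d\ge1$ is denoted by $\mathcal C(s,d)$.

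### 2.2 Setting

We observe copies of $(x,y)\in\Sigma^n\times\{0,1\}$, where $x$ has an unknown distribution $D$. Our goal is a classifier whose error is at most $\mathrm{opt}+\varepsilon$, where
$$
\mathrm{opt}=\min_{f\in\mathcal C(s,d)}P\{f(x)\ne y\}.
$$

We measure dependence by rank. For $v\subseteq[n]$, let $\mathrm{rank}_D(v)$ be the rank of the matrix with rows indexed by $x_v$, columns indexed by $x_{v^c}$, and entries $D(x_v,x_{v^c})$. If $x_v$ and $x_{v^c}$ are conditionally independent given a latent variable with $k$ values, then $\mathrm{rank}_D(v)\le k$.

We consider rooted binary trees with leaf set $[n]$, and identify each node with the set of leaves below it. Suppose that $\mathrm{rank}_D(v)\le k$ at every node of a known tree $\mathcal T_0$. By Lemma S1, we can compute from $\mathcal T_0$ a tree $\mathcal T$ of depth $h=O(\log n)$ on which all ranks are at most $\kappa=k^2$. Unless stated otherwise, nodes refer to $\mathcal T$.

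### 2.3 A Predictive Stratification Approach

A *stratification* $S$ assigns to each node $v$ a function $S_v$ of $x_v$ with at most $M$ values. At a leaf, $S_{\{i\}}=x_i$. At an internal node $v$ with children $v'$ and $v''$,
$$
C_v=(S_{v'},S_{v''}),\qquad S_v=\phi_v(C_v)
$$
for some map $\phi_v$. At the root, $S_v$ is constant.

Each stratification defines a *surrogate* distribution $Q$ on $\Sigma^n$, which is used only in the analysis. Start from the root. Whenever an internal node $v$ has received the value $a$, draw the values of its two children from $D(C_v=\cdot\mid S_v=a)$, using fresh randomness. Let $Q$ be the law of the resulting leaves $x$. The drawn pair always maps to $a$ under $\phi_v$, so the value generated at each node $v$ equals $S_v(x)$. Thus the strata form a fully observed Markov tree under $Q$.

We compare $D$ and $Q$ through a few strata at a time. A *frontier of order $j$* is a partition $F$ of $[n]$ into nodes, obtained from $\{[n]\}$ by $j$ successive splits of a node into its children. Let $\mathcal F_m$ be the set of frontiers of order at most $m$, and write $S_F=(S_v)_{v\in F}$. A frontier is determined by its set of split nodes, so $|\mathcal F_m|\le n^m$.

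The first step seeks a stratification for which every $S_F$ with $F\in\mathcal F_m$ has nearly the same law under $D$ and $Q$. For each internal node $v$ other than the root, we keep a list $\mathcal W_v$ of functions of $x_{v^c}$. Given an empirical distribution $\widehat D$, we compare two values $c,c'$ of $C_v$ by
$$
\widehat\Delta_v(c,c')=\max_{W\in\mathcal W_v}\big\|\widehat D(W=\cdot\mid C_v=c)-\widehat D(W=\cdot\mid C_v=c')\big\|_1, \tag{1}
$$
and merge values that are close. Once all nodes have been processed, the new strata outside $v$ are added to $\mathcal W_v$, and the stratification is rebuilt. This produces stratifications $S^1,\ldots,S^R$.

In the second step, let $\Phi(x)$ be the vector of all indicators $1\{S^r_F(x)=\sigma\}$, where $r\le R$, $F\in\mathcal F_m$, and $\sigma$ ranges over the tuples of strata on $F$. From $N'$ new observations $(x^{(j)},y^{(j)})$, we solve the linear program
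$$
\widehat\beta\in\mathop{\rm arg\,min}_{\|\beta\|_\infty\le\Gamma}\ \frac1{N'}\sum_{j=1}^{N'}\big|y^{(j)}-\beta^{T}\Phi(x^{(j)})\big|, \tag{2}
$$
and threshold the fitted function, as in Kalai et al. (2008). Algorithm 1 gives the details.

---

**Algorithm 1** Learning via predictive stratification

**Input:** the tree $\mathcal T$, the rank bound $\kappa$, the order $m$, the tolerance $\delta$, the coefficient bound $\Gamma$, the accuracy $\varepsilon$, and the sample sizes $N,N'$.

1. Set $\eta=\delta/(20\kappa m)$, $M=\max\{q,\lceil(3/\eta)^\kappa\rceil+1\}$ and $R=\lceil n\kappa\log(1/\eta)\rceil$. Initialize each $\mathcal W_v$ with one constant function.
2. **Stratification:** For $r=1,\ldots,R$:
   - For each internal node $v$ other than the root, taking children before parents:
     - Draw $N$ fresh observations of $x$, with empirical law $\widehat D$. Call a value $c$ *frequent* if $\widehat D(C_v=c)\ge\eta/M^2$.
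     - Greedily choose a maximal set of frequent values, called representatives, whose pairwise distances (1) exceed $3\eta$. If there are more than $M-1$, stop and report failure.
     - Let $\phi_v$ map each frequent value to a nearest representative, and all other values to one residual stratum.
   - Denote the resulting stratification by $S^r$.
   - For every $F\in\mathcal F_m$ and every internal $v\in F$ other than the root, add $S^r_{F\setminus\{v\}}$ to $\mathcal W_v$.
3. **Regression:** Compute $\widehat\beta$ by (2).
4. With $J=\lceil8/\varepsilon\rceil$, choose $\widehat u\in\{1/J,2/J,\ldots,1\}$ to minimize the error of $1\{\widehat\beta^T\Phi(x)\ge u\}$ on $N'$ further observations.

**Output:** $\widehat f(x)=1\{\widehat\beta^T\Phi(x)\ge\widehat u\}$.

---

**Remark 1.** Grouping histories by their predictive distributions is the idea behind causal states (Shalizi and Crutchfield, 2001). Enlarging a family of tests until a model passes them appears in automata learning (Angluin, 1987) and in regularity lemmas (Trevisan et al., 2009). Here the tests are generated by the model itself. Refining the strata once for every new test could multiply their number in each round. Rebuilding them avoids this, because the conditional laws at a node lie in a space of dimension at most $\kappa$, however long its list becomes.

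### 2.4 Example: hidden Markov and other latent variable models

In a hidden Markov model, $Z_1,\ldots,Z_n$ is a Markov chain on $[k]$. Given the chain, the $x_i$ are independent, and the law of $x_i$ depends only on $Z_i$. The transition and emission probabilities may vary with $i$ and may vanish. Let the nodes of $\mathcal T_0$ be the prefixes $[i]$ and the singletons $\{i\}$. Conditioning on $Z_i$ separates each of these two sets from its complement, so both have rank at most $k$. Only the order of the coordinates and an upper bound on $k$ need to be known.

The same reasoning covers a latent tree model with known topology. It also covers a Markov random field with a known tree decomposition of width $w$, in which each variable has at most $b$ values and any subset of the variables is hidden. Attach each observed variable as a leaf to a bag containing it, make the tree binary by duplicating bags, delete branches with no observed leaves, and suppress nodes with one child. Each resulting cut is separated by a single bag, so we may take $k=b^{w+1}$, whatever the strength of the interactions.

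Noisy parity illustrates why $D$ need not be estimated. Let $x_1,\ldots,x_{n-1}$ be uniform bits, and let $x_n$ be the parity of an unknown set of more than $m+2$ of them, flipped with probability $1/4$. This is a hidden Markov model with four states. Run with exact probabilities, Algorithm 1 places all configurations of each internal node in one stratum. The surrogate is then uniform, at total variation distance $1/4$ from $D$, yet it agrees with $D$ on every $S_F$ with $F\in\mathcal F_m$.

## 3 Theoretical Results

In this section, we give guarantees for the two steps of Algorithm 1 under the following conditions.

- **A1.** A binary tree $\mathcal T_0$ and an integer $k$ are given such that $\mathrm{rank}_D(v)\le k$ at every node $v$ of $\mathcal T_0$.
- **A2.** The observations are independent copies of $(x,y)$.

Assumption A1 places no lower bound on probabilities or singular values, and it does not require a representation by nonnegative latent weights. Assumption A2 places no restriction on the conditional law of $y$ given $x$. We begin with the stratification step.

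**Theorem 1** (Accuracy of the stratification step). *Suppose that A1 and A2 hold. Let $m\ge1$ be an integer, let $\delta,\alpha\in(0,1)$, and set*
$$
N=\Big\lceil 32M^4\eta^{-4}\big\{M^{m+2}+\ln(2R^2n^{m+1}/\alpha)\big\}\Big\rceil .
$$
*With probability at least $1-\alpha/2$, the stratification step does not report failure, and for some $r\le R$ the stratification $S=S^r$ and its surrogate $Q$ satisfy*
$$
\max_{F\in\mathcal F_m}\|D_{S_F}-Q_{S_F}\|_1\le\delta. \tag{3}
$$

The logarithm of the running time grows only linearly in $\log(1/\delta)$, so a quasi-polynomially small tolerance is affordable. There is no need to identify the successful round, since the regression uses the features from all rounds. The next theorem is our main result.

**Theorem 2** (Prediction error of the final classifier). *Suppose that A1 and A2 hold. Fix $d\ge1$, let $\varepsilon,\alpha\in(0,1)$, and put $L=\log\{nskq/(\varepsilon\alpha)\}$. Choose $m,\delta,\Gamma,N'$ as in Section S4 and $N$ as in Theorem 1. Then Algorithm 1 uses at most*
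$$
\exp\{O(k^2L^{6d+8})\}
$$
*observations and time, and with probability at least $1-\alpha$ its output satisfies*
$$
P\{\widehat f(x)\ne y\}\le\min_{f\in\mathcal C(s,d)}P\{f(x)\ne y\}+\varepsilon .
$$

The exponent is the product of the order $m=O(L^{3d+4})$ and the description length $\log M=O(k^2L^{3d+4})$ of a stratum. We have not optimized the power of $L$. Together with Section 2.4, the theorem has the following consequence.

**Corollary 1.** *For every fixed depth, polynomial-size circuits can be learned from random examples with arbitrary labels, to excess error $1/\mathrm{poly}(n)$, in time $\exp\{(\log n)^{O(1)}\}$ under each of the following:*

1. *every unknown hidden Markov model with $(\log n)^{O(1)}$ states and an alphabet of polynomial size;*
2. *every marginal of a Markov random field with unknown potentials, variables of constant range, and a known tree decomposition of width $O(\log\log n)$.*

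**Remark 2.** In contrast to the general frameworks of Chandrasekaran et al. (2026) and Feng et al. (2026), Theorem 2 requires no mixing or local sampling condition, and it allows hidden variables and hard constraints. Those works also cover high-temperature models on graphs of large treewidth, which A1 does not. In contrast to Blais et al. (2010), we allow exponentially many latent configurations and do not estimate the covariate distribution. Since the uniform distribution has $k=1$, the lower bound of Kharitonov (1993) rules out polynomial time in Corollary 1, under its cryptographic assumption.

## 4 Discussion

We have shown that the quasi-polynomial learnability of constant-depth circuits extends to all distributions of polylogarithmic rank on a known tree, including distributions that are believed to be hard to estimate. A latent model has to reproduce only those features of the covariates that are needed to approximate the circuits, and such a model can be built by matching blocks on their predictive behavior. The stratification step uses no labels, so the same strata serve every outcome defined on the same covariates.

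The result has three limitations. First, the running time is exponential in $k^2$, because the strata discretize a space of that dimension. We do not know whether quasi-polynomial time is possible with polynomially many hidden states. Second, the tree must be known. This is automatic for sequences, but not for a latent tree with unknown topology. Third, the transfer from the surrogate to the true distribution uses properties specific to constant-depth circuits, and classes such as halfspaces would need a separate argument.

# Supplementary Materials

## S1 Balancing the tree

The following construction is standard tree balancing, as in Brent (1974).

**Lemma S1.** *Under A1, one can compute in polynomial time a binary tree $\mathcal T$ on $[n]$ of depth $h\le3\lceil\log_{3/2}n\rceil$ such that $\mathrm{rank}_D(v)\le k^2$ at every node.*

*Proof.* Call a set admissible if it is a node of $\mathcal T_0$, or has the form $u\setminus w$ with $w$ a proper descendant of $u$ in $\mathcal T_0$. For fixed $x_{u\setminus w}$, regard $D$ as a matrix indexed by $x_w$ and $x_{u^c}$. Its columns lie in the column space of the cut at $w$, and its rows lie in the row space of the cut at $u$. All these matrices therefore lie in one tensor product of two spaces of dimension at most $k$. Hence every admissible set has rank at most $k^2$.

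We split admissible sets recursively. Given a node $u$ with $|u|\ge2$, repeatedly descend to the larger child until first reaching a node $w$ with $|w|\le2|u|/3$. Then $|w|>|u|/3$, and we split $u$ into $w$ and $u\setminus w$.

A set $A=u\setminus w$ is the disjoint union of the nodes $A_1,\ldots,A_l$ that hang off the path from $u$ to $w$, listed in order. Unions of consecutive $A_i$ are admissible. Let $j$ be the first index with $|A_1\cup\cdots\cup A_j|\ge|A|/2$. At most two levels of splits separate $\bigcup_{i<j}A_i$, $A_j$ and $\bigcup_{i>j}A_i$, omitting empty sets. The two unions have size at most $|A|/2$. A third level splits the node $A_j$ as above, unless it is a singleton.

Within three levels, every piece is thus a singleton or has shrunk to at most $2/3$ of the original size. ∎

## S2 Proof of Theorem 1

In Steps 1–3, $v$ is an internal node other than the root. Let $\mathcal W_v^r$ be its list at the start of round $r$, and let $\mathcal W_v^{R+1}$ be its final list.

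Let $\mathcal V_v$ be the span of the rows $D(x_v,\cdot)$, regarded as signed measures on $\Sigma^{v^c}$. Its dimension is at most $\kappa$. On $\mathcal V_v$, define a seminorm and a norm by
$$
\|\lambda\|_{v,r}=\max_{W\in\mathcal W_v^r}\|\lambda_W\|_1,\qquad \nu_{v,r}(\lambda)=\max\{\|\lambda\|_{v,r},\ \eta\|\lambda\|_1\}.
$$
The lists only grow, and taking images does not increase the $\ell_1$ norm. Hence
$$
\eta\|\lambda\|_1\le\nu_{v,r}(\lambda)\le\nu_{v,r+1}(\lambda)\le\|\lambda\|_1. \tag{S.1}
$$
In any round, $C_v$ is a function of $x_v$. So for each value $c$ of positive probability, the conditional law $\lambda^c=D(x_{v^c}=\cdot\mid C_v=c)$ belongs to $\mathcal V_v$.

**Step 1: sampling error.** Put $\xi=\eta^2/(2M^2)$. When node $v$ is processed in round $r$, the functions $C_v$ and $W\in\mathcal W_v^r$ are determined by earlier samples, and $(C_v,W)$ takes at most $M^{m+2}$ values. Conditionally on the earlier samples, the Cauchy–Schwarz inequality gives
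$$
\mathbb E\|\widehat D_{(C_v,W)}-D_{(C_v,W)}\|_1\le(M^{m+2}/N)^{1/2}\le\xi/2.
$$
Changing one observation changes this distance by at most $2/N$. By the bounded differences inequality, the distance exceeds $\xi$ with probability at most $\exp(-N\xi^2/8)$. There are at most $R^2n^{m+1}$ triples $(r,v,W)$. By the choice of $N$, all these distances are at most $\xi$ with probability at least $1-\alpha/2$. We work on this event.

For nonzero nonnegative vectors $a$ and $b$, we have $\big\|a/\|a\|_1-b/\|b\|_1\big\|_1\le2\|a-b\|_1/\|a\|_1$. Thus, for every frequent $c$ and every $W\in\mathcal W_v^r$,
$$
\|\widehat D(W=\cdot\mid C_v=c)-\lambda^c_W\|_1\le2\xi M^2/\eta=\eta.
$$
Consequently, for frequent $c$ and $c'$,
$$
\big|\widehat\Delta_v(c,c')-\|\lambda^c-\lambda^{c'}\|_{v,r}\big|\le2\eta. \tag{S.2}
$$
Since $C_v$ has at most $M^2$ values, the residual stratum has empirical mass at most $\eta$. Its true mass is at most $\eta+\xi\le2\eta$.

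**Step 2: number and diameter of the strata.** By (S.2), the conditional laws of distinct representatives are more than $\eta$ apart in $\|\cdot\|_{v,r}$, and they lie in its unit ball. Compare volumes in the quotient of $\mathcal V_v$ by the kernel of this seminorm. The balls of radius $\eta/2$ around these laws are disjoint and lie in the ball of radius $1+\eta/2$. There are therefore at most $(1+2/\eta)^\kappa\le M-1$ representatives, and the algorithm does not report failure.

By maximality, each frequent value is within empirical distance $3\eta$ of its representative. If frequent values $c,c'$ share a stratum in round $r$, then (S.2) and $\|\lambda^c-\lambda^{c'}\|_1\le2$ give
$$
\nu_{v,r}(\lambda^c-\lambda^{c'})\le8\eta. \tag{S.3}
$$

**Step 3: a stable round.** Call round $r$ stable at $v$ if $\nu_{v,r+1}\le2\kappa\,\nu_{v,r}$ on $\mathcal V_v$. We bound the number of unstable rounds by the determinant exchange argument used for barycentric spanners (Awerbuch and Kleinberg, 2008).

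Let $j=\dim\mathcal V_v$, fix coordinates on $\mathcal V_v$, and put
$$
V_r=\max\{|\det(\lambda_1,\ldots,\lambda_j)|:\ \nu_{v,r}(\lambda_i)\le1\text{ for all }i\}.
$$
By (S.1), the sequence $V_r$ is positive and nonincreasing, and $V_1/V_{R+1}\le\eta^{-\kappa}$.

Suppose that round $r$ is unstable at $v$. Choose $\lambda$ with $\nu_{v,r}(\lambda)=1$ and $\nu_{v,r+1}(\lambda)>2\kappa$. Write $\lambda=\sum_ia_i\lambda_i$ in a basis attaining $V_{r+1}$. Then $\sum_i|a_i|\ge\nu_{v,r+1}(\lambda)>2\kappa$, so some $|a_i|>2$. Replacing $\lambda_i$ by $\lambda$ gives a basis that is feasible for $V_r$, and hence $V_r>2V_{r+1}$.

Each node is therefore unstable in at most $\kappa\log(1/\eta)$ rounds. There are fewer than $n$ internal nodes, so some round $r\le R$ is stable at all of them. Fix this round and let $S=S^r$.

**Step 4: comparison with the surrogate.** Let $F'\in\mathcal F_m$ be obtained from $F$ by splitting $v$, and put $W=S_{F\setminus\{v\}}$. Then $S_F=(S_v,W)$ and $S_{F'}=(C_v,W)$. Let $\mathsf K$ be the Markov kernel that replaces the value $a$ of $S_v$ by a draw from $D(C_v=\cdot\mid S_v=a)$ and keeps $W$. By the definition of the surrogate, $Q_{S_{F'}}=Q_{S_F}\mathsf K$. Moreover,
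$$
\|D_{S_{F'}}-D_{S_F}\mathsf K\|_1=\sum_cD(C_v=c)\,\big\|D(W=\cdot\mid C_v=c)-D\{W=\cdot\mid S_v=\phi_v(c)\}\big\|_1. \tag{S.4}
$$

If $v$ is the root, $W$ is constant and (S.4) vanishes. Otherwise $W\in\mathcal W_v^{r+1}$. For frequent $c$, the second conditional law in (S.4) is an average of $\lambda_W^{c'}$ over values $c'$ in the same stratum. By stability and (S.3), its distance from $\lambda_W^c$ is at most $16\kappa\eta$. The residual stratum contributes at most $4\eta$ in total. Hence (S.4) is at most $20\kappa\eta=\delta/m$.

Markov kernels do not increase $\ell_1$ distance, so
$$
\|D_{S_{F'}}-Q_{S_{F'}}\|_1\le\|D_{S_F}-Q_{S_F}\|_1+\delta/m.
$$
The distance is zero for the frontier of order zero. Induction on the order proves (3). ∎

## S3 Two approximation lemmas

Given a stratification $S$, an *$S$-polynomial of order $m$ and weight $B$* is a function
$$
g(x)=\sum_{F\in\mathcal F_m}g_F(S_F(x))\qquad\text{with}\qquad\sum_F\|g_F\|_\infty\le B.
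$$
Two frontiers have a common refinement whose set of split nodes is the union of theirs, and the strata on that refinement determine the strata on both. Hence orders add and weights multiply under products. A circuit input $1\{x_i\in A\}$ has order $h$ and weight one, by splitting the ancestors of leaf $i$. Finally, (3) implies that every $S$-polynomial $g$ of order $m$ and weight $B$ satisfies
$$
|\mathbb E_Dg-\mathbb E_Qg|\le B\delta. \tag{S.5}
$$

We use two published results.

**Fourier tail bound** (Tal, 2017). For every $d'\ge2$, there is a constant $c_{d'}$ with the following property. If $H$ is computed by a circuit on Boolean variables of depth at most $d'$ and size at most $s'\ge2$, then its Fourier coefficients under the uniform distribution satisfy, for every $t$,
$$
\sum_{|T|\ge t}\widehat H(T)^2\le2\cdot2^{-t/\{c_{d'}(\log s')^{d'-1}\}}. \tag{S.6}
$$

**Efron–Stein decomposition** (O'Donnell, 2014, Section 8.3). A function $\psi$ of finitely many independent variables $(\omega_v)$ has an orthogonal decomposition $\psi=\sum_U\psi^U$, where
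$$
\psi^U=\sum_{A\subseteq U}(-1)^{|U\setminus A|}\,\mathbb E(\psi\mid\omega_A).
$$
Thus $\psi^U$ depends only on $\omega_U$, and $\|\psi^U\|_\infty\le2^{|U|}\|\psi\|_\infty$. If $\omega'$ agrees with $\omega$ on $A$ and is an independent copy elsewhere, then $\mathbb E\{\psi(\omega)\psi(\omega')\}=\sum_{U\subseteq A}\mathbb E(\psi^U)^2$.

The next lemma moves an approximation from a product space to the surrogate by inverting a sampler. This strategy goes back to Furst et al. (1991), and it was developed for graphical models in the first version of Chandrasekaran et al. (2026). The reduction to uniform bits through two independent copies follows Blais et al. (2010). What matters here is that the bounds depend neither on $M$ nor on the transition probabilities.

**Lemma S2.** *Let $S$ be any stratification, with surrogate $Q$. Let $g\in\mathcal C(s',d')$ with $d'\ge2$, let $\gamma\in(0,1)$, and put*
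$$
t=\big\lceil c_{d'}(\log s')^{d'-1}\log(4h/\gamma)\big\rceil.
$$
*There is an $S$-polynomial $\widetilde g$ of order $2th^2$ and weight $(2n)^{2th}$ such that $\mathbb E_Q(g-\widetilde g)^2\le\gamma$.*

*Proof.* For each internal node $v$, let $\omega_v$ be a random table with one entry for each stratum $a$ of positive probability. The entry $\omega_v(a)$ has law $D(C_v=\cdot\mid S_v=a)$, and all entries of all tables are independent. Reading the tables from the root downward produces a string $G(\omega)$ with law $Q$. Put $\psi=g\circ G$, and take its Efron–Stein decomposition with the tables as coordinates.

We first treat one level of the tree. For $0\le\ell<h$, let $I_\ell$ be the set of internal nodes at depth $\ell$. Let $\omega^0$ and $\omega^1$ be copies of $\omega$ that agree outside $I_\ell$ and are independent on $I_\ell$. For $z\in\{0,1\}^{I_\ell}$, let $\omega^z$ use the table $\omega_v^{z_v}$ at each $v\in I_\ell$ and the common tables elsewhere. Put $H(z)=\psi(\omega^z)$.

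Fix $\omega^0$ and $\omega^1$. The values generated at depths up to $\ell$ do not depend on $z$. Each deeper leaf depends on $z$ only through the bit of its unique ancestor in $I_\ell$. Every input of $g$ therefore becomes a constant or a literal in $z$, so $H$ is a circuit of size at most $s'$ and depth at most $d'$. By (S.6),
$$
\sum_{|T|\ge t}\widehat H(T)^2\le\gamma/(2h). \tag{S.7}
$$

For $\rho\in[0,1]$, let $z$ be uniform, and let $z'$ agree with $z$ in each coordinate independently with probability $(1+\rho)/2$. We compute $\mathbb E\{H(z)H(z')\}$ in two ways, conditioning either on the tables or on $(z,z')$. This gives
$$
\mathbb E\sum_T\rho^{|T|}\widehat H(T)^2=\sum_U\Big(\frac{1+\rho}2\Big)^{|U\cap I_\ell|}\mathbb E(\psi^U)^2.
$$
Both sides are polynomials in $\rho$. Summing the coefficients of $\rho^j$ over $j\ge t$ and using (S.7), we obtain
$$
\sum_UP\{\mathrm{Bin}(|U\cap I_\ell|,1/2)\ge t\}\,\mathbb E(\psi^U)^2\le\gamma/(2h).
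$$
The binomial probability is at least $1/2$ when $|U\cap I_\ell|\ge2t$. The sum of $\mathbb E(\psi^U)^2$ over such sets $U$ is thus at most $\gamma/h$.

Every $U$ with $|U|>2th$ has at least $2t$ elements at some level. Summing over the $h$ levels shows that $\psi_0=\sum_{|U|\le2th}\psi^U$ satisfies $\mathbb E(\psi-\psi_0)^2\le\gamma$.

On the support of $Q$, define $\widetilde g(x)=\mathbb E\{\psi_0\mid G(\omega)=x\}$. Since $\psi=g\circ G$, Jensen's inequality gives $\mathbb E_Q(g-\widetilde g)^2\le\gamma$. It remains to represent $\widetilde g$ as an $S$-polynomial.

The values generated by the tables are the strata of the generated string, so
$$
\{G(\omega)=x\}=\bigcap_v\{\omega_v(S_v(x))=C_v(x)\},
$$
where the intersection is over internal nodes. Given this event, the tables remain independent, and the law of $\omega_v$ depends on $x$ only through $C_v(x)$. Thus $\mathbb E\{\psi^U\mid G(\omega)=x\}$ is a function of $(C_v(x))_{v\in U}$, bounded by $2^{|U|}$. Extend this function by zero to tuples that do not occur under $Q$.

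Splitting the nodes of $U$ and all their ancestors gives a frontier of order at most $h|U|$ whose strata determine $(C_v)_{v\in U}$. Hence $\widetilde g$ has order $2th^2$, and its weight is at most
$$
\sum_{j\le2th}\binom{n-1}{j}2^j\le(2n)^{2th}. \qquad ∎
$$

The second lemma is the probabilistic polynomial construction of Beigel et al. (1991) and Tarui (1993), with the error-detecting circuit of Braverman (2010). We include the proof to record a bound on the coefficients.

**Lemma S3.** *Let $f\in\mathcal C(s,d)$, let $\mu$ be any distribution on $\Sigma^n$, and let $\theta\in(0,1)$. Put*
$$
\Lambda=(\lceil\log(2s)\rceil+1)\lceil6\ln(s/\theta)\rceil,\qquad B_0=2,\qquad B_j=(4sB_{j-1})^\Lambda.
$$
*There are a circuit $\mathcal E\in\mathcal C(5\Lambda s^2,d+2)$ and a polynomial $p$ of degree at most $\Lambda^d$ in the inputs of $f$ such that:*

1. *$\mathbb E_\mu\mathcal E\le\theta$;*
2. *$p(x)=f(x)$ whenever $\mathcal E(x)=0$;*
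3. *the absolute coefficients of each of $p$ and $1-p$ sum to at most $B_d$.*

*Proof.* By De Morgan's laws, we may regard every gate as an OR of at most $2s$ possibly negated inputs or earlier gates, say $g_1,\ldots,g_l$. For each gate and each $j=0,\ldots,\lceil\log(2s)\rceil$, draw $\lceil6\ln(s/\theta)\rceil$ independent subsets $A\subseteq[l]$, including each index independently with probability $2^{-j}$. This gives $\Lambda$ subsets per gate. Replace the gate by
$$
1-\prod_A\Big(1-\sum_{i\in A}g_i\Big),
$$
and replace each negation by subtraction from one. Composing these expressions defines $p$, which has degree at most $\Lambda^d$. Property 3 follows by induction on the depth, since $1+(1+2sB_{j-1})^\Lambda\le B_j$.

Say that a gate *fails* at $x$ if its true value is one and none of its subsets contains exactly one index $i$ with $g_i(x)=1$. Here all values are those of the original circuit. Let $\mathcal E$ indicate that some gate fails. If none does, induction over the gates gives $p(x)=f(x)$, which is property 2.

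For each pair $(A,i)$, one AND gate tests whether $i$ is the unique true index in $A$. One further AND gate per original gate tests for failure, and a final OR computes $\mathcal E$. The depth is at most $d+2$, and the size is at most $2s+2\Lambda s^2+1\le5\Lambda s^2$.

Fix $x$ and a gate with $w\ge1$ true inputs, and choose $j$ with $2^{j-1}<w\le2^j$. A subset drawn at rate $2^{-j}$ contains exactly one of these inputs with probability $w2^{-j}(1-2^{-j})^{w-1}\ge1/6$. The gate therefore fails with probability at most $\theta/s$. Taking a union bound over gates and averaging over $x\sim\mu$, we find a choice of subsets that satisfies property 1. ∎

## S4 Proof of Theorem 2

**Step 1: parameters.** Put $\theta=\varepsilon/48$, and take $\Lambda$ and $B=B_d$ from Lemma S3. Put $\gamma=\varepsilon/(64B^2)$, and take $t$ from Lemma S2 with $s'=5\Lambda s^2$ and $d'=d+2$. Set
$$
m=2(h\Lambda^d+2th^2),\qquad \Gamma=\big[1+B\{1+(2n)^{2th}\}\big]^2,\qquad \delta=\frac{\varepsilon}{32\Gamma}.
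$$
None of these quantities depends on $D$, on the stratification, or on $M$. We have $h=O(L)$, $\Lambda=O(L^2)$, $\log B=O(L^{2d+1})$ and $t=O(L^{3d+2})$. It follows that
$$
m,\quad \log\Gamma,\quad \log(1/\delta),\quad \log(1/\eta)\quad\text{are all }O(L^{3d+4}). \tag{S.8}
$$
Condition on a run of the stratification step for which the conclusion of Theorem 1 holds, and let $S$ and $Q$ satisfy (3).

**Step 2: approximation under $D$.** We show that every $f\in\mathcal C(s,d)$ is within $\varepsilon/4$ in $L^1(D)$ of an $S$-polynomial of order $m$ and weight $\Gamma$. The construction adapts that of Braverman (2010), with $Q$ in place of the uniform distribution.

Apply Lemma S3 with $\mu=(D+Q)/2$ to obtain $p$ and $\mathcal E$. Then $\mathbb E_D\mathcal E+\mathbb E_Q\mathcal E\le2\theta$. Both $p$ and $1-p$ are $S$-polynomials of order $h\Lambda^d$ and weight $B$, and in particular they are bounded in absolute value by $B$. Apply Lemma S2 to $\mathcal E$ to obtain $\widetilde{\mathcal E}$ with $\mathbb E_Q(\mathcal E-\widetilde{\mathcal E})^2\le\gamma$. Define
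$$
g_0=\{1-p(1-\widetilde{\mathcal E})\}^2,\qquad g_1=\{1-(1-p)(1-\widetilde{\mathcal E})\}^2.
$$
These are nonnegative $S$-polynomials of order $m$ and weight $\Gamma$. At each point $x$, one of three cases holds:

- If $\mathcal E=0$ and $f=0$, then $g_0=1$ and $g_1=\widetilde{\mathcal E}^2$.
- If $\mathcal E=0$ and $f=1$, then $g_0=\widetilde{\mathcal E}^2$ and $g_1=1$.
- If $\mathcal E=1$, then $g_0+g_1\le4+4B^2(\mathcal E-\widetilde{\mathcal E})^2$.

Consequently, on all of $\Sigma^n$,
$$
g_0+g_1\le1+3\mathcal E+4B^2(\mathcal E-\widetilde{\mathcal E})^2, \tag{S.9}
$$
and both $g_1-f+\mathcal E$ and $g_0-(1-f)+\mathcal E$ are nonnegative. The latter two facts give
$$
|g_1-f|\le(g_1-f+\mathcal E)+\mathcal E\le g_0+g_1-1+3\mathcal E.
$$
Take expectations under $D$, apply (S.5) to $g_0+g_1$, and then use (S.9) under $Q$. We obtain
$$
\begin{aligned}
\mathbb E_D|g_1-f|&\le\mathbb E_Q(g_0+g_1)-1+2\Gamma\delta+3\,\mathbb E_D\mathcal E\\
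&\le6\theta+4B^2\gamma+2\Gamma\delta=\frac\varepsilon8+\frac\varepsilon{16}+\frac\varepsilon{16}=\frac\varepsilon4 .
\end{aligned} \tag{S.10}
$$

**Step 3: regression.** Let $f$ attain $\mathrm{opt}$. Since $S$ is one of $S^1,\ldots,S^R$, we can write $g_1=\beta_*^T\Phi$ with $\|\beta_*\|_\infty\le\Gamma$. By (S.10),
$$
\mathbb E|y-\beta_*^T\Phi(x)|\le\mathrm{opt}+\varepsilon/4.
$$

The vector $\Phi$ has at most $K=Rn^mM^{m+1}$ coordinates. On the feasible set of (2), the loss lies in $[0,1+K\Gamma]$ and is $K$-Lipschitz in $\beta$ with respect to $\|\cdot\|_\infty$. This set has a net of radius $\varepsilon/(32K)$ with at most $(1+64K\Gamma/\varepsilon)^K$ points. Take
$$
N'=\Big\lceil128(1+K\Gamma)^2\varepsilon^{-2}\big\{K\ln(1+64K\Gamma/\varepsilon)+\ln(8/\alpha)\big\}\Big\rceil.
$$
By Hoeffding's inequality, with probability at least $1-\alpha/4$, the empirical and expected losses differ by at most $\varepsilon/16$ on the net. They then differ by at most $\varepsilon/8$ on the whole feasible set. On this event, $\widehat g=\widehat\beta^T\Phi$ satisfies
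$$
\mathbb E|y-\widehat g(x)|\le\mathrm{opt}+\varepsilon/2.
$$

For each $(x,y)$, the fraction of thresholds $u\in\{1/J,\ldots,1\}$ with $1\{\widehat g(x)\ge u\}\ne y$ is at most $|y-\widehat g(x)|+1/J$. Some threshold therefore has error at most $\mathrm{opt}+5\varepsilon/8$. By Hoeffding's inequality again, with probability at least $1-\alpha/4$, the final sample estimates the errors of all $J$ thresholds to within $\varepsilon/8$. The selected threshold then has error at most $\mathrm{opt}+7\varepsilon/8$. The three failure probabilities sum to at most $\alpha$.

**Step 4: running time.** Every stratification is stored as fewer than $n$ tables with at most $M^2$ entries each. Every list contains at most $1+Rn^m$ functions, each evaluated from these tables. Algorithm 1 therefore runs in time polynomial in $n$, $K$, $M$, $N$, $N'$ and $\log\Gamma$. By (S.8), $\log M=O(k^2L^{3d+4})$, and the logarithms of $K$, $N$ and $N'$ are all $O(k^2L^{6d+8})$. This gives the stated bound on the time and the number of observations. ∎
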